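\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Claim}[Thm]{Claim}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Exl}[Thm]{Example}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{defnintro}[thmintro]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\dimrok}{\dim_{\mathrm{Rok}}}
\newcommand{\Ynr}{Y_{\mathrm{nr}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}

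\title{The exact nuclear dimension and Rokhlin dimension of free flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the nuclear dimension of the crossed product by a free flow on a finite dimensional, locally compact, second countable space $Y$. It equals $\max\{1,\dim\Ynr-1\}$, where $\Ynr$ is the set of non-recurrent points, unless the crossed product is AF; this exception does not occur for compact $Y$. We also show that such a flow has Rokhlin dimension at most one, and for compact $Y$ we decide when the value is zero. This replaces the quadratic and linear estimates in the main theorem of Hirshberg, Szab\'o, Winter and Wu by optimal ones. As a consequence, we obtain the nuclear dimension of the crossed product by every aperiodic homeomorphism of a finite dimensional compact metrizable space.
\end{abstract}

\maketitle
\tableofcontents

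\section*{Introduction}

\noindent
A flow can be studied through its crossed product $C^*$-algebra, and one would like to know which features of the orbits survive this passage. Nuclear dimension \cite{WZ} is a natural test case. It extends covering dimension, so one might expect it to measure the size of the orbit space. For simple $C^*$-algebras, however, its only values are $0$, $1$ and $\infty$ \cite{CETWW,CE}. The crossed product by a free minimal flow on a finite dimensional space therefore forgets the dimension of the space altogether. This paper identifies exactly how much dimension a free flow retains.

Hirshberg, Szab\'o, Winter and Wu introduced Rokhlin dimension for flows in \cite{HSWW}. Their main result, \cite[Theorem E, Corollaries 9.1 and 9.2]{HSWW}, says that a free flow on a space $Y$ of finite dimension $m$ induces a flow $\alpha$ on $C_0(Y)$ with
\[
\dimrok(\alpha)\le 5m+4\qquad\text{and}\qquad \dimnuc(C_0(Y)\rtimes\R)\le 10(m+1)^2-1 .
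\]
The proof rests on the long thin covers of \cite{BLR,KR}. Hirshberg and Wu \cite{HW} later removed freeness from the second statement and lowered the bound to $5m^2+12m+6$. Enstad, Favre and Raum \cite{EFR} extended the method to groups of polynomial growth.

Exact values have been available in special situations. By the recent preprint \cite{OA}, a separable $C^*$-algebra of finite nuclear dimension without elementary subquotients is $\mathcal Z$-stable and has nuclear dimension at most one. For free flows, this is the case in which every point is recurrent. Once elementary subquotients are present, one meets the open question of whether the nuclear dimension of an extension is the larger of those of the ideal and the quotient \cite[Problem LXXXII]{STW}. Brake and Winter \cite{BW} settled this for the Toeplitz algebra. Evington, Faurot and Schafhauser \cite{EFS} obtain a nearly optimal bound for full extensions with stable ideal. The crossed product of a free flow may have infinitely many ideals, though, and its extensions need not be full.

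Our answer involves the following set.

\begin{defnintro}
Let $\Phi$ be a flow on $Y$. A point $y$ is \emph{recurrent} if $\Phi_{t_k}y\to y$ for some sequence with $|t_k|\to\infty$. We write $\Ynr$ for the set of all other points, with the convention $\dim\emptyset=-1$.
\end{defnintro}

Our main result is the formula below; see Theorem~\ref{thm:main}.

\begin{thmintro}\label{intro:main}
Let $\Phi$ be a free flow on a locally compact, second countable Hausdorff space $Y$ of finite covering dimension. Then
\[
\dimnuc(C_0(Y)\rtimes\R)=\max\{1,\ \dim\Ynr-1\},
\]
unless $C_0(Y)\rtimes\R$ is AF. The exception does not occur if $Y$ contains a nonempty compact invariant set.
\end{thmintro}

In particular, the bound $\max\{1,m-1\}$ always holds, and recurrent points contribute nothing beyond the value one. The extension question has a positive answer for these algebras. Moreover, an aperiodic homeomorphism of a nonempty finite dimensional compact metrizable space $X$ satisfies $\dimnuc(C(X)\rtimes\Z)=\max\{1,\dim X_{\mathrm{nr}}\}$. Both facts are proved in Section~\ref{sec:cons}.

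For the Rokhlin dimension, the dependence on $m$ disappears completely; see Theorem~\ref{thm:rok} and Proposition~\ref{prop:zero}.

\begin{thmintro}\label{intro:rok}
In the situation of Theorem~\ref{intro:main}, $\dimrok(\alpha)\le1$. For compact $Y$, the value is zero if and only if the asymptotic cycles of classes in $H^1(Y;\Z)$ uniformly approximate every constant function on the space of invariant probability measures.
\end{thmintro}

The same construction shows that for flows on arbitrary separable $C^*$-algebras, Rokhlin dimension with commuting towers is $0$, $1$ or $\infty$. For automorphisms, Vaidyanathan \cite{Va} has shown by obstruction theory that the possible values are $0$, $1$, $2$ and $\infty$.

The proof of Theorem~\ref{intro:main} uses neither long thin covers nor $\mathcal Z$-stability. We cut the orbits into bounded pieces and colour the space of pieces with the prescribed number of colours. Two small regions stay uncoloured: the cuts, and a set of recurrent pieces. We arrange that the orbit passes through many near-copies of each such region, on which one colour takes the values $0,1/N,\dots,1$. An almost central unitary then absorbs the uncoloured weight into that colour.

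Several ingredients have earlier sources. Guo, Li, Zhang and Zhu \cite{GLZZ} dispose of the weight on a boundary by means of distant places of the same local type, in their work on uniform Roe algebras. Absorbing a transition region into one colour is also the theme of \cite{BW,EFS}. Our general position and marker arguments are variants of those of Lindenstrauss \cite{Li} and Gutman \cite{Gu}; for flows, see Gutman and Shi \cite{GS}. The projections in Section~\ref{sec:nuc} come from Berg's technique \cite{Be}.

\section{Preliminaries}

\noindent
We begin with conventions, and then prove the lower bound in Theorem~\ref{intro:main}.

\begin{Notation}
Throughout, $Y$ is a nonempty, locally compact, second countable Hausdorff space with a flow $\Phi$. We put $\alpha_t(f)=f\circ\Phi_{-t}$ and $A=C_0(Y)\rtimes_\alpha\R$, and write $u_t\in\mathcal M(A)$ for the canonical unitaries. A function $a\in C_c(\R\times Y)$ stands for $\int a(t,\cdot)u_t\,dt\in A$. The representations $\pi_y$ on $L^2(\R)$, $y\in Y$, given by
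\[
(\pi_y(f)\xi)(t)=f(\Phi_ty)\xi(t),\qquad (\pi_y(u_\tau)\xi)(t)=\xi(t-\tau),
\]
are jointly faithful on $\mathcal M(A)$. For $a\in A$ and a bounded interval $J$, set
\[
a^J(y)=1_J\pi_y(a)1_J .
\]
Then $a^J\in C_0(Y,\mathcal K(L^2(J)))$, as one checks on $C_c(\R\times Y)$. Translation identifies $a^{\tau+J}(y)$ with $a^J(\Phi_\tau y)$.
\end{Notation}

\begin{Notation}
A locally compact set $\Sigma\subseteq Y$ is a \emph{slice} if $\Phi\colon\Sigma\times\R\to Y$ is a local homeomorphism. If it is injective on $\Sigma\times J$, for a bounded open interval $J$, we call the open set $\Phi_J(\Sigma)$ a \emph{tube}. For a free flow, every point lies on a slice \cite[Lemma 2.11]{BLR}. Given $J$, we obtain a tube by shrinking the slice around that point.

A \emph{pass} of $y$ through the tube is a time $\tau$ with $\Phi_\tau y\in\Sigma$. A bounded function $x\colon\Sigma\to\mathcal B(L^2(J))$ acts in $\pi_y$ as $x(\Phi_\tau y)$ on $L^2(\tau+J)$ for each pass $\tau$, and as zero elsewhere. This embeds $C_0(\Sigma)\otimes\mathcal K(L^2(J))$ into $A$, as one sees from continuous compactly supported kernels. The other operators that we define pass by pass will be finite sums of scalars and of terms $fu_\tau$ with $f\in C_c(Y)$. They are therefore multipliers of $A$.
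\end{Notation}

Recall that $\dimnuc A\le n$ if the identity is a point-norm limit of maps $\sum_{c=0}^n\eta_c\psi_c$, where $\psi_c\colon A\to F_c$ is c.p.c., $F_c$ is finite dimensional and $\eta_c\colon F_c\to A$ is c.p.c.\ of order zero. Nuclear dimension does not increase on passing to ideals or quotients, and it is invariant under stabilization. It equals $\dim X$ on $C_0(X)$ for second countable $X$, and the separable algebras on which it vanishes are exactly the AF algebras \cite[Section 2]{WZ}.

From dimension theory \cite{En} we use the subspace theorem, the countable closed sum theorem, and two facts about a nonempty compact metrizable space $Z$. First, $\dim(Z\times[0,1])=\dim Z+1$. Second, if $\dim Z\le d$, then the maps $Z\to\R^{d+1}$ omitting $0$ are dense in the uniform norm.

\begin{Lemma}\label{lem:lower}
Suppose that $\Phi$ is free. Then $\Ynr$ is invariant and $\sigma$-compact, and $\dimnuc A\ge\dim\Ynr-1$.
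\end{Lemma}

\begin{proof}
Invariance is clear. For a slice $\Sigma$, let $\Sigma^*$ be the set of points of $\Sigma$ whose orbit meets $\Sigma$ only once. Returning to $\Sigma$ at a nonzero time is an open condition. Hence $\Sigma^*$ is closed in $\Sigma$, and $\Phi_\R(\Sigma^*)$ is closed in the open invariant set $\Phi_\R(\Sigma)$. The local homeomorphism $\Phi$ restricts to a homeomorphism $\Sigma^*\times\R\to\Phi_\R(\Sigma^*)$. Thus $C_0(\Sigma^*)\otimes\mathcal K$ is a quotient of an ideal of $A$, and $\dim\Sigma^*\le\dimnuc A$.

Clearly $\Sigma^*\subseteq\Ynr$. Conversely, by freeness, a non-recurrent point of $\Sigma$ is isolated in the intersection of $\Sigma$ with its orbit. It therefore lies in $V^*$ for some $V$ from a countable base of $\Sigma$. Countably many slices meet all orbits, so $\Ynr$ is a countable union of sets $\Phi_\R(V^*)\cong V^*\times\R$. The sum theorem finishes the proof.
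\end{proof}

\section{Strands, walls and markers}

\noindent
This section contains the topological input. The following definition applies to any flow.

\begin{Def}
A compact set $C\subseteq Y$ is \emph{short} if it contains no orbit. Its \emph{strands} are the maximal orbit segments in it. A \emph{bundle} is a short set whose strands all have length at least $1$. For a bundle $C$, we denote by $S$ the set of strands and give it the quotient topology under the map $q\colon C\to S$.
\end{Def}

As $T\to\infty$, the compact sets $\{y:\Phi_{[-T,T]}y\subseteq C\}$ decrease to the union of the orbits in $C$. So a short set has strands of bounded length, and it has a short compact neighbourhood. The bound on the lengths makes ``lying on the same strand'' a closed relation. Consequently $S$ is compact and metrizable, and the strands contained in a given open subset of $Y$ form an open subset of $S$.

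For the rest of the section, $\Phi$ is free and $m=\dim Y<\infty$.

\begin{Lemma}\label{lem:walls}
Let $C$ be a bundle and let $n\ge\max\{0,\dim\Ynr-1\}$. Then $\dim S\le m$. Suppose that $K_i\subseteq V_i\subseteq S$ for $i=1,\dots,p$, with $K_i$ compact and $V_i$ open. Then there are open sets $K_i\subseteq G_{c,i}\subseteq V_i$, for $c=0,\dots,n$, such that the \emph{walls} $W_c=\bigcup_i\partial G_{c,i}$ have the following properties:
\begin{enumerate}
\item no orbit contains more than $m$ strands belonging to $W_0\cup\dots\cup W_n$;
\item every strand in $W_0\cap\dots\cap W_n$ consists of recurrent points.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $L$ exceed the lengths of all strands. Choose countably many compact subsets $Z$ of slices which together meet every orbit, with $\Phi$ injective on each $Z\times[0,L]$. For rational $t$, the map $z\mapsto q(\Phi_tz)$ embeds $Z\cap\Phi_{-t}(C)$ into $S$. Strands have positive length, so the ranges of these maps cover $S$, and $\dim S\le m$. If $Z'\subseteq Z\cap\Ynr$ is compact, then $Z'\times[0,L]$ embeds into $\Ynr$, so $\dim Z'\le n$. By Lemma~\ref{lem:lower}, the non-recurrent strands therefore form a countable union of compact sets of dimension at most $n$.

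By restricting the above maps to small compact sets from a countable base, we also obtain countably many tuples $(\phi_0,\dots,\phi_m)$ of embeddings into $S$ with the following properties. The members of a tuple have a common compact domain of dimension at most $m$ and pairwise disjoint ranges. Any $m+1$ distinct strands on one orbit have the form $\phi_0(z),\dots,\phi_m(z)$ for some tuple and some $z$.

Consider the families $(f_{c,i})$ in $C(S,\R)$ with $f_{c,i}>0$ on $K_i$ and $f_{c,i}<0$ off $V_i$. They form a nonempty open subset of a Banach space. Impose the following countably many conditions:
\begin{itemize}
\item for each tuple and each choice of indices $(c_\nu,i_\nu)$, the map $(f_{c_\nu,i_\nu}\circ\phi_\nu)_{\nu=0}^m$ omits $0$;
\item on each of the above compact sets of non-recurrent strands, and for each choice of $i_0,\dots,i_n$, the map $(f_{c,i_c})_{c=0}^n$ omits $0$.
\end{itemize}
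Each condition is open. It is also dense, by the dimension bounds and Tietze's theorem. By Baire's theorem some family satisfies all of them. Put $G_{c,i}=\{f_{c,i}>0\}$.
\end{proof}

\begin{Lemma}\label{lem:markers}
Let $K\subseteq Y$ be compact, let $T>0$, and let $\mathcal V$ be an open cover of $Y$. There are finitely many pairwise disjoint tubes $\Phi_{(0,T)}(\Sigma_i)$ and compact sets $Z_i\subseteq\Sigma_i$ such that each $\Sigma_i$ lies in a member of $\mathcal V$, and every orbit contained in $K$ meets $\bigcup_iZ_i$.
\end{Lemma}

\begin{proof}
If $Z$ is a small compact neighbourhood of a point in a slice, then $\Phi_{[0,1]}(Z)$ is a bundle with strand space $Z$. By Lemma~\ref{lem:walls}, the point therefore has arbitrarily small relatively open neighbourhoods $O$ in the slice, with compact closure in it, such that $\overline O\setminus O$ meets each orbit finitely often. Choose such sets $O_1,\dots,O_p$, each inside a member of $\mathcal V$, so that each $\Phi_{(0,T)}(O_i)$ is a tube and the sets $\Phi_{(-1,1)}(O_i)$ cover $K$. Put
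\[
\Sigma_i=O_i\setminus\Phi_{[-T,T]}(\overline O_1\cup\dots\cup\overline O_{i-1}).
\]
The resulting tubes are disjoint.

Given an orbit in $K$, let $i$ be the least index such that it visits $\overline O_i$ at arbitrarily large times. All sufficiently late visits lie in $\Sigma_i$. The open sets $\Phi_\R(\Sigma_i)$ thus cover the union of the orbits in $K$. That union is compact, which yields the sets $Z_i$.
\end{proof}

\section{Rokhlin dimension}

\noindent
A flow $\alpha$ on a separable $C^*$-algebra $D$ has Rokhlin dimension at most $d$ if, for every $p\in\R$, the continuous central sequence algebra $F^{(\alpha)}_\infty(D)$ contains normal contractions $x_0,\dots,x_d$ with $\sum_jx_j^*x_j=1$ and $\tilde\alpha_{\infty,t}(x_j)=e^{ipt}x_j$ for all $t$. For the version with commuting towers, the $x_j$ are required to commute.

For $D=C_0(Y)$ the two versions agree. By \cite[Lemma 2.8]{HSWW}, they amount to the following. For all $p\in\R$, $\delta>0$ and compact $K\subseteq Y$, there are contractions $x_0,\dots,x_d\in C_0(Y)$ such that, on $K$,
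\begin{equation}\label{eq:rok}
\Big|1-\sum_j|x_j|^2\Big|\le\delta\qquad\text{and}\qquad|\alpha_t(x_j)-e^{ipt}x_j|\le\delta\quad(|t|\le1).
\end{equation}
The next two lemmas hold for any flow on $Y$.

\begin{Lemma}\label{lem:clock}
If $C$ is short, there is a continuous function $f\colon Y\to\R$ with $f(\Phi_ty)=f(y)+t$ whenever $t\ge0$ and $\Phi_{[0,t]}y\subseteq C$.
\end{Lemma}

\begin{proof}
Choose $\chi\in C_c(Y,[0,1])$ with short support and equal to $1$ on $C$. Put
\[
f(y)=\int_0^\infty\min_{0\le s\le s'}\chi(\Phi_{-s}y)\,ds' .
\]
The integrand is continuous, and it vanishes for $s'$ beyond a bound independent of $y$. So $f$ is continuous. If $\Phi_{[0,t]}y\subseteq C$, the integrand for $\Phi_ty$ equals $1$ for $s'\le t$, and afterwards it is the integrand for $y$ shifted by $t$.
\end{proof}

\begin{Lemma}\label{lem:two}
Let $K$ be compact and put $K'=\Phi_{[-1,1]}(K)$. Let $h\colon Y\to[0,1]$ be continuous and $\ell^{-1}$-Lipschitz along orbits. Suppose that $K'\cap\supp h$ and $K'\cap\supp(1-h)$ are short. Then for every $p\in\R$ there are contractions $x_0,x_1\in C_0(Y)$ which satisfy \eqref{eq:rok} with $\delta=\pi/\ell$ and have $|x_0|^2+|x_1|^2=1$ on $K$.
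\end{Lemma}

\begin{proof}
Put $h_0=\sin(\pi h/2)$ and $h_1=\cos(\pi h/2)$. Let $f_j$ be given by Lemma~\ref{lem:clock} for $K'\cap\supp h_j$. Set $x_j=\chi h_je^{-ipf_j}$, where $\chi\in C_c(Y,[0,1])$ equals $1$ on $K'$.

Let $y\in K$ and $|t|\le1$. If $h_j$ has no zero on the segment from $y$ to $\Phi_{-t}y$, then
\[
|x_j(\Phi_{-t}y)-e^{ipt}x_j(y)|=|h_j(\Phi_{-t}y)-h_j(y)|\le\pi/(2\ell).
\]
Otherwise both $|x_j(\Phi_{-t}y)|$ and $|x_j(y)|$ are at most $\pi/(2\ell)$.
\end{proof}

From now on, $\varphi_\ell$ denotes the function on $\R$ which vanishes off $[0,3\ell]$, equals $1$ on $[\ell,2\ell]$, and is affine on the two remaining intervals.

\begin{Thm}\label{thm:rok}
\begin{enumerate}
\item If $\Phi$ is free and $\dim Y<\infty$, then $\dimrok(\alpha)\le1$.
\item For a flow on a separable $C^*$-algebra, the Rokhlin dimension with commuting towers is $0$, $1$ or $\infty$.
\end{enumerate}
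\end{Thm}

\begin{proof}
(1) Given $K$ and $\ell$, apply Lemma~\ref{lem:markers} to $K'=\Phi_{[-1,1]}(K)$ and $T=5\ell$. Choose $\mu_i\in C_c(\Sigma_i,[0,1])$ equal to $1$ near $Z_i$, and put $h=\sum_i\mu_i\otimes\varphi_\ell(\cdot-\ell)$. The support of $h$ lies in the disjoint tubes, so it is short. Every orbit in $K'$ meets the interior of $\{h=1\}$. Thus Lemma~\ref{lem:two} applies.

(2) Suppose that the dimension is $d<\infty$. Fix $p$ and $\ell$, and let $L>3\ell(d+1)$. Commuting towers for the frequency $2\pi/L$ give a unital equivariant $*$-homomorphism $C(S^{2d+1})\to F_\infty^{(\alpha)}(D)$. Here the unit sphere of $\C^{d+1}$ carries the flow $z\mapsto e^{-2\pi it/L}z$. Choose a continuous $\kappa\colon[0,1]\to[0,1]$ which vanishes near $0$ and equals $1$ on $[\frac12(d+1)^{-1/2},1]$. Taking arguments in $[0,2\pi)$, put
\[
h(z)=\max_j\ \kappa(|z_j|)\,\varphi_\ell\big(\tfrac L{2\pi}\arg z_j\big).
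\]
In one period, an orbit spends time at most $3\ell(d+1)<L$ in $\supp h$. It also meets the interior of $\{h=1\}$, since some $|z_j|$ is at least $(d+1)^{-1/2}$.

Lemma~\ref{lem:two} now yields two commuting normal contractions in $F_\infty^{(\alpha)}(D)$ with $x_0^*x_0+x_1^*x_1=1$, which satisfy the eigenvalue relation up to $\pi/\ell$ for $|t|\le1$. Letting $\ell\to\infty$ and taking a diagonal sequence of representatives, as in \cite[Lemma 2.8]{HSWW}, makes the relation exact.
\end{proof}

Now let $Y$ be compact. For $v\in C(Y,\T)$, write $v(\Phi_ty)=v(y)e^{i\theta_v(y,t)}$, with $\theta_v$ continuous and $\theta_v(y,0)=0$. For an invariant probability measure $\mu$, put $\widehat v(\mu)=\int\theta_v(y,1)\,d\mu(y)$. This is Schwartzman's asymptotic cycle \cite{Sc}, evaluated on $[v]\in H^1(Y;\Z)$.

\begin{Prop}\label{prop:zero}
For a flow on a compact space $Y$, one has $\dimrok(\alpha)=0$ if and only if every real constant is a uniform limit of functions $\widehat v$.
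\end{Prop}

\begin{proof}
Suppose that $x_0$ satisfies \eqref{eq:rok} on $Y$ with $d=0$ and small $\delta$. Then for $v=\overline{x_0}/|x_0|$, the function $\theta_v(\cdot,1)$ is uniformly close to $p$.

Conversely, suppose that $\sup_\mu|\widehat v(\mu)-p|<\delta$. The cocycle identity gives $\theta_v(y,L)=\int_0^L\theta_v(\Phi_sy,1)\,ds+O(1)$. Weak$^*$ limits of long orbit averages are invariant measures. Hence, for large $L$, we have $|\theta_v(y,L)/L-p|<\delta$ for all $y$. Put $w(y)=v(y)\exp\big(\frac iL\int_0^L\theta_v(y,s)\,ds\big)$. The cocycle identity also gives
\[
\theta_w(y,t)=\frac1L\int_0^t\theta_v(\Phi_sy,L)\,ds .
\]
So $x_0=\overline w$ satisfies \eqref{eq:rok}.
\end{proof}

\section{Ladders}

\noindent
In this section and the next, $\Phi$ is free, $m=\dim Y<\infty$, and
\[
n=\max\{1,\dim\Ynr-1\}.
\]
Our aim here is to colour the strands of a bundle with $n+1$ colours, up to an error which can be absorbed. The absorption rests on the following matrix lemma. For $N\ge1$, put
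\[
\Delta(\lambda)=\diag\big(\lambda,\,0,\tfrac1N,\tfrac2N,\dots,1\big)\in M_{N+2}.
\]

\begin{Lemma}\label{lem:ladder}
There is a map $\upsilon$ from $\R^2$ to the unitary group of $M_{N+2}$ which is $2N$-Lipschitz in each variable, satisfies $\upsilon(\lambda,\lambda)=1$, and has
\[
\|\upsilon(\lambda,\lambda')\Delta(\lambda)\upsilon(\lambda,\lambda')^*-\Delta(\lambda')\|\le4/N\qquad(\lambda,\lambda'\in[0,1]).
\]
\end{Lemma}

\begin{proof}
Number the coordinates from $0$. Set $v(0)=1$. For $\lambda\in[\frac jN,\frac{j+1}N]$, let $v(\lambda)$ be $v(\frac jN)$ followed by the rotation through the angle $\frac\pi2(N\lambda-j)$ in the coordinates $j$ and $j+1$. By induction, conjugation by $v(\frac jN)$ moves the entry $\lambda$ to position $j$ and keeps the other entries in order.

For $\lambda\in[\frac jN,\frac{j+1}N]$, the resulting matrix is within $1/N$ of
\[
\diag\big(0,\tfrac1N,\dots,\tfrac jN,\tfrac jN,\dots,1\big).
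\]
This matrix commutes with the rotation and is within $1/N$ of $\Delta(0)$. Hence $\|v(\lambda)\Delta(\lambda)v(\lambda)^*-\Delta(0)\|\le2/N$. Extend $v$ constantly on both sides of $[0,1]$, and put $\upsilon(\lambda,\lambda')=v(\lambda')^*v(\lambda)$.
\end{proof}

\begin{Notation}
Let $C$ be a bundle. For a strand $\sigma=\Phi_I(y)$, put $\pi_\sigma(b)=b^I(y)$. Let $B$ be the $C^*$-algebra of all $b\in A$ such that, for every $y$, the operator $\pi_y(b)$ is the direct sum of its compressions to the strands on the orbit of $y$. In particular, $b$ vanishes off $C$. Each $\pi_\sigma$ represents $B$ by compact operators, and $\|b\|=\sup_\sigma\|\pi_\sigma(b)\|$.

A function $k\in C(S)$ acts on $B$ as a central multiplier, through any bounded continuous extension of $k\circ q$ to $Y$. It satisfies $\pi_\sigma(kb)=k(\sigma)\pi_\sigma(b)$.
\end{Notation}

The next lemma is the usual local approximation argument for $C(S)$-algebras.

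\begin{Lemma}\label{lem:local}
Let $D\subseteq B$ be a $C^*$-subalgebra, let $\mathcal G\subseteq D$ be finite, and let $\sigma\in S$ and $\eps>0$. There are a finite dimensional $C^*$-algebra $F$, a c.p.c.\ map $\psi\colon A\to F$, a c.p.c.\ order zero map $\eta\colon F\to D$ and a neighbourhood $V$ of $\sigma$ such that
\[
\|\pi_{\sigma'}(b-\eta\psi(b))\|<\eps\qquad(b\in\mathcal G,\ \sigma'\in V).
\]
\end{Lemma}

\begin{proof}
The algebra $\pi_\sigma(D)$ consists of compact operators, so it has an approximate unit of finite rank projections $\Pi$. Put $F=\Pi\pi_\sigma(D)\Pi$ for a large such $\Pi$. Let $\psi$ be compression to $\Pi$, followed by a conditional expectation onto $F$. The inclusion $F\subseteq\pi_\sigma(D)$ lifts to a c.p.c.\ order zero map $\eta\colon F\to D$ \cite[Proposition 1.2.4]{Wi}. This gives the estimate at $\sigma$.

It remains to see that $\sigma\mapsto\|\pi_\sigma(b)\|$ is upper semicontinuous for $b\in B$. Write $\sigma=\Phi_I(y)$ and suppose that $\|\pi_\sigma(b)\|<\eps$. By compactness of the operators, there is an open interval $J\supseteq I$ such that $\|b^J(y)\|<\eps$ and $\Phi_J(y)$ has its endpoints outside $C$. Both properties persist for $y'$ in an open neighbourhood $O$ of $y$. Every strand in the open set $\Phi_J(O)$ lies in a single segment $\Phi_J(y')$, so $b$ has norm less than $\eps$ on it.
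\end{proof}

\begin{Prop}\label{prop:transversal}
Let $C$ be a bundle, $\mathcal U$ an open cover of $S$, $\mathcal G\subseteq B$ a finite set of contractions, and $\eps>0$. There are functions $k_0,\dots,k_n,\rho\in C(S,[0,1])$ with sum $1$, and a unitary $U\in\mathcal M(A)$, such that:
\begin{enumerate}
\item each $k_c$ is a finite sum of nonnegative continuous functions with pairwise disjoint supports, each support lying in a member of $\mathcal U$;
\item $\|[U,b]\|\le\eps$ and $\|Uk_0bU^*-(k_0+\rho)b\|\le\eps$ for all $b\in\mathcal G$.
\end{enumerate}
\end{Prop}

\begin{proof}
Put $M=m(m+1)$ and fix an integer $N\ge6M/\eps$. Apply Lemma~\ref{lem:walls} to a finite subcover of $\mathcal U$ and a compact shrinking of it. Off $W_c$, the least $i$ with $\sigma\in G_{c,i}$ is a locally constant function of $\sigma$. So $S\setminus W_c$ is a finite disjoint union of open sets, each in a member of $\mathcal U$. Put $W=\bigcup_cW_c$ and $Q=\bigcap_cW_c$.

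\smallskip
\emph{Step 1: the rungs.}
Call $(J,\Sigma,V)$ a \emph{frame} if $\Phi_J(\Sigma)$ is a tube and $V\supseteq\Sigma$ is an open subset of $Y$ such that, for all $y,y'\in V$ and $b\in\mathcal G$:
\begin{itemize}
\item the endpoints of $\Phi_J(y)$ lie outside $C$;
\item $\|b^J(y)-b^J(y')\|\le1/N$.
\end{itemize}
Every strand lies in the tube of some frame. Hence we can cover $Q$ by finitely many compact sets $Q_\beta\subseteq Q$, with $q^{-1}(Q_\beta)$ inside the tube of a frame $(J_\beta,\Sigma_\beta,V_\beta)$. Let $X_\beta\subseteq\Sigma_\beta$ be the projection of $q^{-1}(Q_\beta)$ to the slice. It is compact. By Lemma~\ref{lem:walls}, it consists of recurrent points and meets every orbit finitely often. Let $L$ exceed the lengths of all $J_\beta$.

We construct pairwise disjoint compact sets $R_0,\dots,R_N\subseteq S\setminus W$, each containing only finitely many strands of any orbit, with the following property. For all $\beta$, $j$ and $x\in X_\beta$, there is a time $\tau_j$ such that
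\begin{equation}\label{eq:rung}
\Phi_{\tau_j}x\in V_\beta\qquad\text{and}\qquad q\big(C\cap\Phi_{\tau_j+\overline J_\beta}(x)\big)\subseteq R_j .
\end{equation}
Only finitely many times will be used at each stage. The absolute value of each will exceed by $L$ those of $0$ and of all times used at earlier stages.

Suppose that $R_0,\dots,R_{j-1}$ have been chosen, and let $x\in X_\beta$. The orbit of $x$ contains only finitely many strands from the compact set $W\cup R_0\cup\dots\cup R_{j-1}$. Since $x$ is recurrent, there are times $\tau$ of arbitrarily large absolute value such that $\Phi_\tau x\in V_\beta$ and $\Phi_{\tau+\overline J_\beta}(x)$ meets none of these strands. For a fixed such $\tau$, both properties hold on a compact neighbourhood $X'$ of $x$ in $X_\beta$. Cover each $X_\beta$ by finitely many such sets $X'$, and let $R_j$ be the union of the corresponding sets $q(C\cap\Phi_{\tau+\overline J_\beta}(X'))$. Strands have length at least $1$, so $R_j$ contains only finitely many strands of any orbit. This completes the induction.

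Choose pairwise disjoint compact neighbourhoods $R_j'\subseteq S\setminus W$ of the sets $R_j$.

\smallskip
\emph{Step 2: the ladders.}
Let $x\in X_\beta$, with times $\tau_0,\dots,\tau_N$ as in \eqref{eq:rung}, and write $J=J_\beta$. Let $\Sigma$ be a sufficiently small neighbourhood of $x$ in $\Sigma_\beta$. By freeness, the $N+2$ tubes $\Phi_J(\Sigma)$ and $\Phi_{\tau_j+J}(\Sigma)$ are then pairwise disjoint. Moreover, \eqref{eq:rung} holds for every point of $\Sigma$, with $R_j'$ in place of $R_j$. We call such a system $(J,\Sigma,(\tau_j)_j)$ a \emph{ladder}.

Since $\dim S\le m$, we can cover $Q$ by compact sets $Q^1,\dots,Q^p\subseteq Q$ with multiplicity at most $m+1$, such that $q^{-1}(Q^i)\subseteq\Phi_{J^i}(\Sigma^i)$ for a ladder $(J^i,\Sigma^i,(\tau^i_j)_j)$. Let $X^i\subseteq\Sigma^i$ be the projection of $q^{-1}(Q^i)$ to the slice. An orbit contains at most $m$ strands of $Q$. It therefore carries at most $M$ pairs $(i,s)$ with $s\in X^i$.

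Choose $T$ such that all the intervals $J^i$ and $\tau^i_j+J^i$ lie in $(-T,T)$. By shrinking each $\Sigma^i$ to a neighbourhood of $X^i$, we may assume:
\begin{equation}\label{eq:sparse}
\text{an orbit segment of length $2MT$ carries at most $M$ pairs $(i,s)$ with $s\in\Sigma^i$.}
\end{equation}
Indeed, otherwise we could pass to the limit and find $M+1$ pairs with $s\in X^i$ on one orbit. They would remain distinct, because passes through one tube are uniformly separated.

\smallskip
\emph{Step 3: the functions and unitaries.}
The open sets $S\setminus W_c$ and $\{\sigma:\sigma\subseteq\Phi_{J^i}(\Sigma^i)\}$ cover $S$. Choose a subordinate partition of unity $k_0,\dots,k_n,\rho_1,\dots,\rho_p$. The sets $R_j'$ are disjoint and avoid $W_0\cup W_1$. After taking convex combinations near them, we may thus assume that
\[
k_0=j/N\quad\text{and}\quad k_1=1-j/N\qquad\text{on }R_j' .
\]
This is where we use $n\ge1$. Property (1) holds.

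Put $\rho=\sum_i\rho_i$ and $\kappa_i=k_0+\rho_1+\dots+\rho_i$, for $i=0,\dots,p$. Then $\kappa_i=j/N$ on $R'_j$. Extend $k_0\circ q$ to a bounded continuous real function on $Y$, and extend $\rho_i\circ q$ to one with compact support in $\Phi_{J^i}(\Sigma^i)$.

Fix $i$, and drop it from the notation for the ladder. Over $s\in\Sigma$, identify
\begin{equation}\label{eq:space}
L^2(J)\oplus\bigoplus_{j=0}^NL^2(\tau_j+J)=L^2(J)\otimes\C^{N+2}.
\end{equation}
Let $U_i$ act on this space as multiplication by $t\mapsto\upsilon(\kappa_{i-1}(\Phi_ts),\kappa_i(\Phi_ts))$, and as the identity outside these spaces. The matrix entries of $\upsilon(\kappa_{i-1},\kappa_i)-1$ have compact support in the tube. So $U_i$ is a unitary in $\mathcal M(A)$.

Let $b\in\mathcal G$. All intervals in \eqref{eq:space} have their endpoints outside $C$, so each summand reduces $\pi_s(b)$. On the space \eqref{eq:space}, the operator $b$ is within $1/N$ of $H=b^J(s)\otimes1$. Likewise, $\kappa_{i-1}b$ and $\kappa_ib$ are within $1/N$ of $\Delta(\kappa_{i-1})H$ and $\Delta(\kappa_i)H$, respectively. Furthermore, $U_i$ commutes with $H$, because it is constant along strands and $H$ vanishes off $C$. Outside the spaces \eqref{eq:space}, we have $U_i=1$ and $\rho_ib=0$. Lemma~\ref{lem:ladder} therefore gives
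\begin{equation}\label{eq:step}
\|[U_i,b]\|\le2/N\qquad\text{and}\qquad\|U_i\kappa_{i-1}bU_i^*-\kappa_ib\|\le6/N .
\end{equation}

\smallskip
\emph{Step 4: adding up the errors.}
Put $U=U_p\cdots U_1$ and fix $y\in Y$. Order the pairs $(i,\tau)$ with $\Phi_\tau y\in\Sigma^i$ by time. Split them into clusters wherever two consecutive times differ by more than $2T$. By \eqref{eq:sparse}, a cluster has at most $M$ members.

For each cluster, consider the span of the spaces \eqref{eq:space} of its members. These spans are mutually orthogonal, and they reduce $\pi_y(B)$ and every $\pi_y(U_i)$. On any one of them, $U_i=1$ and $\kappa_ib=\kappa_{i-1}b$ for all but at most $M$ indices $i$. On the complement of all of them, this holds for every $i$. Telescoping \eqref{eq:step} on each span bounds both norms in (2) by $6M/N\le\eps$.
\end{proof}

\section{Nuclear dimension of crossed products}\label{sec:nuc}

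\noindent
To pass from a bundle to all of $A$, we must also absorb the cuts between strands. The cuts need not be recurrent, so their ladders will be built inside a single long tube. We first record a commutator estimate.

\begin{Lemma}\label{lem:comm}
Let $a\in C_c(\R\times Y)$ vanish for $|t|>r$ and satisfy $\int\|a(t,\cdot)\|_\infty\,dt\le1$. Let $f\colon\R\to M_k$ be bounded and $\delta$-Lipschitz.
\begin{enumerate}
\item We have $\|[f,\pi_y(a)\otimes1]\|\le\delta r$ for all $y$.
\item Let $\ell\ge r$, $I=[0,3\ell]$ and $I'=(-\ell,4\ell)$, and suppose that $f$ vanishes off $I$. Let $\tau_1,\dots,\tau_k$ be at least $6\ell$ apart, and suppose that the operators $a^{I'}(\Phi_{\tau_j}y)$ are within $\delta'$ of one another. Let $\widehat f$ act as $f$ on $\bigoplus_jL^2(\tau_j+I)=L^2(I)\otimes\C^k$, and as zero elsewhere. Then $\|[\widehat f,\pi_y(a)]\|\le\delta r+2\delta'\|f\|$.
\end{enumerate}
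\end{Lemma}

\begin{proof}
The commutator of $f$ with translation by $t$ has norm at most $\delta|t|$, which gives (1). In (2), the commutator is unchanged if we replace $\pi_y(a)$ by $\bigoplus_ja^{I'}(\Phi_{\tau_j}y)$. This operator is within $\delta'$ of $a^{I'}(\Phi_{\tau_1}y)\otimes1$, and (1) applies.
\end{proof}

\begin{Thm}\label{thm:main}
Let $\Phi$ be free and $\dim Y<\infty$. If $A=C_0(Y)\rtimes\R$ is not AF, then $\dimnuc A=\max\{1,\dim\Ynr-1\}$. If $Y$ contains a nonempty compact invariant set, then $A$ is not AF.
\end{Thm}

\begin{proof}
If $X\subseteq Y$ is nonempty, compact and invariant, then $K_1(C(X)\rtimes\R)\cong K^0(X)\ne0$ by Connes' Thom isomorphism \cite{Co}. So $A$ has a quotient which is not AF. In view of Lemma~\ref{lem:lower}, it remains to prove that $\dimnuc A\le n$.

Let $\mathcal F\subseteq C_c(\R\times Y)$ be finite, with $\int\|a(t,\cdot)\|_\infty\,dt\le1$ for $a\in\mathcal F$. Choose $r\ge1$ and a compact set $K_0$ such that each $a\in\mathcal F$ is supported in $[-r,r]\times K_0$. Let $0<\eps<1$, fix an integer $N\ge1/\eps$, and put
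\[
\ell=3Nr/\eps,\qquad I=[0,3\ell],\qquad I'=(-\ell,4\ell).
\]
Below, $a$ ranges over $\mathcal F$. We write $x\approx x'$ if $\|x-x'\|$ is bounded by a quantity which depends only on $\eps$ and tends to $0$ with it.

\smallskip
\emph{Step 1: the tubes.}
The range of $y\mapsto(a^{I'}(y))_{a\in\mathcal F}$ is totally bounded. By the pigeonhole principle, there is $T$ with the following property. For every $y\in Y$ there are times
\[
\tau_0<\tau_1<\dots<\tau_{3N+3}\quad\text{in }6\ell\Z\cap[6\ell,T-6\ell]
\]
such that, for each $a$, the operators $a^{I'}(\Phi_{\tau_j}y)$ are within $\eps$ of one another.

Put $J=(0,T)$. Let $K_1$ be a compact neighbourhood of $\Phi_{[-T,T]}(K_0)$, and put $K=\Phi_{[-r,T+r]}(K_1)$. Cover $Y$ by open sets on which every $a^J$ varies by at most $\eps$, and which either lie in $K_1$ or avoid $\Phi_{[-T,T]}(K_0)$. Apply Lemma~\ref{lem:markers} to $K$, $T$ and this cover. Discard the tubes which miss $K_0$. From now on, $i$ ranges over the remaining tubes; these have $\Sigma_i\subseteq K_1$.

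Pick $s_i\in\Sigma_i$, and let $\tau_{i,0},\dots,\tau_{i,3N+3}$ be the above times for $s_i$. For every $s\in\Sigma_i$, the operators $a^{I'}(\Phi_{\tau_{i,j}}s)$ are within $3\eps$ of one another. Choose $\mu_i,\beta_i\in C_c(\Sigma_i,[0,1])$ such that $\mu_i=1$ on a relatively open set $O_i\supseteq Z_i$, and $\beta_i=1$ on $\supp\mu_i$. Put
\[
C_0=\Big(K_0\cup\bigcup_i\overline{\Phi_J(\Sigma_i)}\Big)\setminus\bigcup_i\Phi_{\tau_{i,0}+(\ell,2\ell)}(O_i),\qquad C=\Phi_{[-r,r]}(C_0)\subseteq K .
\]
An orbit contained in $K$ runs through a discarded tube or through some $O_i$. In both cases it avoids $C_0$ for a time longer than $2r$, and so it leaves $C$. Thus $C$ is a bundle. Let $S$ and $B$ be associated to it.

\smallskip
\emph{Step 2: cuts and loops.}
The weight of the cuts is the function
\[
e=\sum_i\mu_i\otimes\varphi_\ell(\cdot-\tau_{i,0})\in C_c(Y).
\]
For $j=0,\dots,N$, we define a projection $P_{ij}$ on $L^2(J)$, which we call a \emph{loop}. Put $\vartheta(t)=\pi t/(6\ell)$ for $t\in I$. On $L^2(\tau_{i,3j+1}+I)\oplus L^2(\tau_{i,3j+3}+I)$, the projection acts as
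\[
\begin{pmatrix}\sin^2\vartheta&\sin\vartheta\cos\vartheta\\ \sin\vartheta\cos\vartheta&\cos^2\vartheta\end{pmatrix}.
\]
It is the identity between these two intervals, and zero elsewhere. In particular, it is the identity on $L^2(\tau_{i,3j+2}+I)$. The loops of one tube are supported at distance at least $3\ell$ from one another and from the cut. Put $P_i=\sum_jP_{ij}$.

The diagonal part of $P_{ij}$ is an $\ell^{-1}$-Lipschitz function on $\R$. Its off-diagonal part is $\ell^{-1}$-Lipschitz and vanishes at the ends of $I$. Applying Lemma~\ref{lem:comm} on each pass, we obtain
\begin{equation}\label{eq:central}
[e,a]\approx0\qquad\text{and}\qquad\Big[\sum_{i,j}f_{ij}\otimes P_{ij},\,a\Big]\approx0\quad\text{for all }f_{ij}\in C_c(\Sigma_i,[0,1]).
\end{equation}

All loops over $s\in\Sigma_i$ lie in $C_0$, and in a single strand $\gamma_i(s)$. The map $\gamma_i\colon\Sigma_i\to S$ is continuous and has finite fibres. The multipliers $1-e$ and $f\otimes P_{ij}$ respect the decomposition into strands, so they multiply $B$ into itself. Moreover, $(1-e)a$ and $(f\otimes P_{ij})a$ belong to $B$, by the definition of $C$.

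Set $\lambda_{0j}=j/N$, $\lambda_{1j}=1-j/N$, and $\lambda_{cj}=0$ for $2\le c\le n$. Define positive contractions
\[
E=1-e-\sum_i\beta_i\otimes P_i,\qquad\Lambda_c=\sum_{i,j}\lambda_{cj}\,\beta_i\otimes P_{ij}.
\]
Then $E+e+\sum_c\Lambda_c=1$.

\smallskip
\emph{Step 3: local approximations.}
For $\sigma\in S$, choose $\chi_i^\sigma\in C_c(\Sigma_i,[0,1])$ equal to $1$ near the compact set $\supp\beta_i\cup\gamma_i^{-1}(\sigma)$. Put
\[
E_\sigma=1-e-\sum_i\chi^\sigma_i\otimes P_i .
\]
This is a positive contraction. By \eqref{eq:central} and polynomial approximation of the square root, $E_\sigma a\approx E_\sigma^{1/2}aE_\sigma^{1/2}$. Since $E_\sigma a\in B$, we also have $E_\sigma^{1/4}a\in B$. Hence $E_\sigma^{1/2}aE_\sigma^{1/2}\in\overline{E_\sigma BE_\sigma}$.

Apply Lemma~\ref{lem:local} to this subalgebra, and precompose the downward map with $x\mapsto E_\sigma^{1/2}xE_\sigma^{1/2}$. We get a c.p.c.\ map $\psi_\sigma\colon A\to F_\sigma$, a c.p.c.\ order zero map $\eta_\sigma\colon F_\sigma\to\overline{E_\sigma BE_\sigma}$ and an open neighbourhood $V_\sigma$ of $\sigma$ such that
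\begin{equation}\label{eq:localapprox}
\pi_{\sigma'}(E_\sigma a)\approx\pi_{\sigma'}(\eta_\sigma\psi_\sigma(a))\qquad(\sigma'\in V_\sigma).
\end{equation}
The closure of $\{0<\chi_i^\sigma<1\}$ is compact and misses $\gamma_i^{-1}(\sigma)$. After shrinking $V_\sigma$, we may therefore assume that
\begin{equation}\label{eq:zeroone}
\chi_i^\sigma\text{ takes only the values $0$ and $1$ on }\gamma_i^{-1}(V_\sigma).
\end{equation}

\smallskip
\emph{Step 4: the colours.}
Apply Proposition~\ref{prop:transversal} to the cover $\{V_\sigma\}$, the set $\{Ea,\Lambda_0a:a\in\mathcal F\}$ and $\eps$. This yields $k_0,\dots,k_n,\rho$ and $U$. Put $\theta_c(a)=k_cEa+\Lambda_ca$. Then
\begin{equation}\label{eq:sum}
a=\sum_{c=0}^n\theta_c(a)+\rho Ea+ea\qquad\text{and}\qquad U\theta_0(a)U^*\approx\theta_0(a)+\rho Ea .
\end{equation}

\begin{Claim}\label{claim:colour}
For each $c$, there are a finite dimensional $C^*$-algebra $F_c$, a c.p.c.\ map $\psi_c\colon A\to F_c$ and a c.p.c.\ order zero map $\eta_c\colon F_c\to A$ with $\theta_c(a)\approx\eta_c\psi_c(a)$.
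\end{Claim}

\begin{Claim}\label{claim:cut}
There is a unitary $U'\in\mathcal M(A)$ with
\[
U'\big(\theta_0(a)+\rho Ea\big)U'^*\approx\theta_0(a)+\rho Ea+ea .
\]
\end{Claim}

Granting these claims, replace $\eta_0$ by $\operatorname{Ad}(U'U)\circ\eta_0$, which is again c.p.c.\ of order zero. By \eqref{eq:sum}, the sum $\sum_{c=0}^n\eta_c\psi_c$ then converges to the identity on $\mathcal F$ as $\eps\to0$. Hence $\dimnuc A\le n$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:colour}]
Write $k_c=\sum_\sigma k^\sigma$. This is a finite sum of nonnegative functions with disjoint supports, and $\supp k^\sigma\subseteq V_\sigma$. Since $E=E_\sigma+\sum_i(\chi_i^\sigma-\beta_i)\otimes P_i$, we have
\begin{equation}\label{eq:split}
\theta_c(a)=\sum_\sigma k^\sigma E_\sigma a+\sum_{i,j}(f_{ij}\otimes P_{ij})a,
\end{equation}
where
\[
f_{ij}=\lambda_{cj}\beta_i+\sum_\sigma(k^\sigma\circ\gamma_i)(\chi_i^\sigma-\beta_i)\in C_c(\Sigma_i,[0,1]).
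\]
By \eqref{eq:localapprox}, the first sum in \eqref{eq:split} is $\approx\sum_\sigma k^\sigma\eta_\sigma\psi_\sigma(a)$. The maps $k^\sigma\eta_\sigma$ are c.p.c.\ of order zero, and their ranges are mutually orthogonal.

We turn to the second sum. Choose finite rank projections $\Pi_{ij}\le P_{ij}$ such that $\psi_{ij}(a)=\Pi_{ij}a^J(s_i)\Pi_{ij}$ is within $\eps$ of $P_{ij}a^J(s_i)P_{ij}$. The operators $P_{ij}a^J(s_i)(1-P_{ij})$ are $\approx0$ by \eqref{eq:central}. For different $j$ they have orthogonal ranges and orthogonal initial spaces, since the loops are more than $2r$ apart. Also $\|a^J(s)-a^J(s_i)\|\le\eps$ on $\Sigma_i$. Therefore
\[
\sum_{i,j}(f_{ij}\otimes P_{ij})a\approx\sum_{i,j}f_{ij}\otimes\psi_{ij}(a).
\]
The maps $x\mapsto f_{ij}\otimes x$, defined on the matrix algebras $\mathcal B(\Pi_{ij}L^2(J))$, are c.p.c.\ of order zero, with mutually orthogonal ranges.

Finally, the two families of maps are orthogonal to each other. Indeed,
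\[
k^\sigma E_\sigma(f_{ij}\otimes P_{ij})=(k^\sigma\circ\gamma_i)(1-\chi_i^\sigma)f_{ij}\otimes P_{ij}.
\]
Suppose that $k^\sigma(\gamma_i(s))\ne0$ and $\chi_i^\sigma(s)\ne1$. Then $\chi_i^\sigma(s)=0$ by \eqref{eq:zeroone}, and so $\beta_i(s)=0$. The other functions $k^{\sigma'}$ vanish at $\gamma_i(s)$, whence $f_{ij}(s)=0$. The displayed product is thus zero, while $\eta_\sigma$ takes values in $\overline{E_\sigma BE_\sigma}$. The direct sum of all these approximations proves the claim.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:cut}]
Let $k\colon Y\to[0,1]$ be a continuous extension of $(k_0+\rho)\circ q$, and put $w=kE+\Lambda_0$. Then $wa=\theta_0(a)+\rho Ea$. Over $s\in\Sigma_i$, identify
\[
L^2(\tau_{i,0}+I)\oplus\bigoplus_{j=0}^NL^2(\tau_{i,3j+2}+I)=L^2(I)\otimes\C^{N+2}.
\]
For $t\in I$, let $\lambda(t)$ and $\lambda'(t)$ be the values at $\Phi_{\tau_{i,0}+t}s$ of the functions
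\[
k(1-e)\qquad\text{and}\qquad k(1-e)+e=1-(1-k)(1-e),
\]
respectively. Let $U'$ act on the above space as $\upsilon(\lambda,\lambda')$, and as the identity outside these spaces. Since $\lambda=\lambda'$ wherever $e$ vanishes, $U'$ is a unitary multiplier.

If $\mu_i(s)\neq0$, then $\beta_i(s)=1$. On $L^2(\tau_{i,3j+2}+I)$ we then have $E=0$ and $\Lambda_0=j/N$. So the above space reduces $w$ and $e$, and on it $w=\Delta(\lambda)$ and $w+e=\Delta(\lambda')$. If $\mu_i(s)=0$, then $U'=1$ and $e=0$ on the pass. Lemma~\ref{lem:ladder} gives
\[
\|U'wU'^*-(w+e)\|\le4/N\le4\eps .
\]

The segment $\Phi_{\tau_{i,0}+I}(s)$ lies in $C$, except possibly for its middle third, and in that case $e=1$ on the middle third. Since $k$ is constant on strands, $\lambda$ and $\lambda'$ are $\ell^{-1}$-Lipschitz. The function $\upsilon(\lambda,\lambda')-1$ is therefore $4N/\ell$-Lipschitz, and it vanishes at the ends of $I$. By Lemma~\ref{lem:comm},
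\[
\|[U',a]\|\le4Nr/\ell+12\eps\le14\eps .
\]
Hence $U'waU'^*\approx U'wU'^*a\approx(w+e)a$, as required.
\end{proof}

\section{Some consequences}\label{sec:cons}

\begin{Cor}
Let $h$ be an aperiodic homeomorphism of a nonempty, finite dimensional, compact metrizable space $X$. Let $X_{\mathrm{nr}}$ be the set of points which are recurrent for neither $h$ nor $h^{-1}$. Then
\[
\dimnuc(C(X)\rtimes_h\Z)=\max\{1,\dim X_{\mathrm{nr}}\}.
\]
\end{Cor}

\begin{proof}
The suspension flow on the mapping torus $Y$ is free. Its crossed product is stably isomorphic to $C(X)\rtimes_h\Z$, by Green's imprimitivity theorem. The set $\Ynr$ is the suspension of the $\sigma$-compact set $X_{\mathrm{nr}}$, so it is either empty or of dimension $\dim X_{\mathrm{nr}}+1$. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{Cor}
Let $\Phi$ be free, let $\dim Y<\infty$, and let $X\subseteq Y$ be closed and invariant. Then
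\[
\dimnuc(C_0(Y)\rtimes\R)=\max\big\{\dimnuc(C_0(Y\setminus X)\rtimes\R),\ \dimnuc(C_0(X)\rtimes\R)\big\}.
\]
\end{Cor}

\begin{proof}
The non-recurrent sets of $X$ and $Y\setminus X$ are $\sigma$-compact, and their union is $\Ynr$. By the sum theorem, $\dim\Ynr$ is the larger of their dimensions. Moreover, an extension is AF if and only if its ideal and quotient are. Apply Theorem~\ref{thm:main} and Lemma~\ref{lem:lower}.
\end{proof}

\begin{Cor}
Let $\Phi$ be a free flow on a closed manifold $Y$ of dimension $m\ge3$. Then $\dimnuc(C(Y)\rtimes\R)=m-1$ if $\Phi$ has a wandering point, and $\dimnuc(C(Y)\rtimes\R)\le m-2$ otherwise. In particular, free volume preserving flows on closed $3$-manifolds yield nuclear dimension one.
\end{Cor}

\begin{proof}
A subset of an $m$-manifold has dimension $m$ exactly when it has nonempty interior \cite{En}. The recurrent points are dense exactly when no point is wandering. For volume preserving flows they are dense by Poincar\'e recurrence.
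\end{proof}

\begin{Exl}
Let $Y=\T^2\times S^k$ with $k\ge1$, with an irrational linear flow on the first factor. If the flow on $S^k$ is trivial, the crossed product has nuclear dimension $1$. If it is the north--south flow, the nuclear dimension is $k+1=\dim Y-1$.

The first factor provides a unitary with asymptotic cycle equal to any element of a dense subgroup of $\R$, so both flows have Rokhlin dimension zero. On the other hand, the minimal flows on $S^3\times S^3$ discussed in \cite[Example 2.5]{HSWW} have Rokhlin dimension exactly one, because $H^1(S^3\times S^3;\Z)=0$.
\end{Exl}

\begin{Rmk}
The tube dimension of \cite{HSWW} is at most $2\dimrok(\alpha)+1$, by \cite[Theorem 8.1]{HSWW}. So Theorem~\ref{thm:rok} also bounds the tube dimension of every free flow on a finite dimensional space by $3$, in place of $5m+4$.
\end{Rmk}

\begin{Rmk}
Freeness is necessary for finite Rokhlin dimension, but not for finite nuclear dimension \cite{HW}. Let $Y_{\mathrm{fix}}$ be the set of fixed points and $Y_{\mathrm{per}}$ the set of all other periodic points. The commutative subquotients suggest that a general flow on a finite dimensional space, with non-AF crossed product, has nuclear dimension
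\[
\max\{1,\ \dim Y_{\mathrm{fix}}+1,\ \dim Y_{\mathrm{per}},\ \dim\Ynr-1\}.
\]
We have proved this only in the free case. The tubes of Section~\ref{sec:nuc} do not exist along short periodic orbits, and we leave the general formula open.
\end{Rmk}

\end{document}
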